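\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[hmargin=2.5cm,vmargin=2.5cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\HH}{\mathbb H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\re}{\mathrm e}
\newcommand{\rd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}

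\title[Ferromagnetism in encapsulated two-dimensional materials]{Ferromagnetism from the many-body Schr\"odinger equation in encapsulated two-dimensional materials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the many-body Schr\"odinger equation, with spin-independent electrostatic forces and no magnetic field, can have ferromagnetic ground states in arbitrarily large samples. The system is a dilute honeycomb bilayer of point nuclei between two conducting electrodes, with one electron per cell. In a range of gate voltages which does not depend on the size of the sample, the ground states form a single multiplet of maximal total spin. Moreover, the low-lying excitation energies are those of the quantum Heisenberg ferromagnet, with an explicit coupling constant, up to a small relative error which is uniform in the size of the sample.
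\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When a 2D material is placed between two electrodes, both its number of electrons and the transverse electric field become adjustable parameters. Ferromagnetism is one of the correlated phases discovered in this way, in materials which contain no magnetic atom. It was observed in twisted bilayer graphene~\cite{Sha19}, and in twisted MoTe$_2$ with one carrier per cell of a honeycomb moir\'e lattice, where it can be switched by the gate voltage~\cite{And23}.

\medskip

Since Heisenberg~\cite{Hei28}, the alignment of spins is attributed to the joint effect of the Pauli principle and of the electrostatic repulsion. This effect often has the opposite sign. A two-electron system has a singlet ground state, and Lieb and Mattis~\cite{LM62} ruled out ferromagnetism on the line. Thouless~\cite{Tho65} pointed out that the sign is governed by parity: processes which permute the electrons evenly favor parallel spins, while odd ones, starting with the exchange of two electrons, oppose them. To verify Heisenberg's picture, or an alternative one, in a model of a realistic quantum system is the sixth of Simon's fifteen problems in mathematical physics~\cite{Sim84}.

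\medskip

The mathematical results on extended systems deal with effective models. For the Hubbard model, they include Nagaoka's theorem on a single hole at infinite repulsion~\cite{Nag66}, Lieb's ferrimagnetism~\cite{Lie89}, the flat-band ferromagnetism of Mielke and Tasaki~\cite{Mie91,Tas92}, and Tasaki's extension to dispersive bands~\cite{Tas95}; see~\cite{Lie93,Tas20} for reviews. Recent preprints on the half-filled model at strong coupling establish a charge gap~\cite{Gro26}, and N\'eel order in dimension at least three~\cite{Nee26}. For twisted bilayer graphene, Becker, Lin and Stubbs~\cite{BLS25} found exact ground states of the interaction projected on the flat bands. Starting from the Schr\"odinger equation, Herring~\cite{Her62} justified the use of spin Hamiltonians for a fixed number of distant atoms.

\medskip

These results do not combine into a statement on the Schr\"odinger equation for a crystal. In a ferromagnet with $n^2$ cells, lowering the total spin by one unit costs an energy of order $n^{-2}$, and a slow rotation of the spins removes the net magnetization at a cost of order one. An approximation with a fixed error per cell, however small, therefore says nothing about the spin of a large sample. The stability theory of gapped phases does not apply directly either, because spin waves are gapless.

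\medskip

In this article, we work in the encapsulated setting of Canc\`es, Gontier and Perrin-Roussel~\cite{CGP26}, who used the screening by the electrodes to construct ground states of Kohn--Sham models. We consider the many-electron Hamiltonian itself, for a honeycomb arrangement of point nuclei whose two sublattices lie at different heights. The gate voltage then shifts the two atomic levels apart by an amount $\omega$. Let $t$ be the tunneling amplitude between neighboring nuclei. We prove in Theorem~\ref{th:main} that, for a dilute lattice, close electrodes and a range of values $\omega\gg t$, \emph{all the electrons have parallel spins in the ground state, whatever the size of the sample}. We also prove that the low-lying spectrum is that of the Heisenberg ferromagnet with coupling $J=12\,t^6/\omega^5$, up to a small \emph{relative} error. This answers Simon's question at zero temperature for Coulomb forces screened by electrodes. To our knowledge, it is the first proof of ferromagnetism for the many-body Schr\"odinger equation of a crystal.

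\medskip

The model is described in Section~\ref{sec:system}. Section~\ref{sec:atoms} gathers one-body estimates of a classical type, see for instance~\cite{FLW18}.

\medskip

Section~\ref{sec:stability} contains our main tool, which shows that a saturated ferromagnet survives small spin-rotation invariant perturbations, possibly unbounded. From Bravyi, Hastings and Michalakis~\cite{BHM10} (see also~\cite{MZ13}) we borrow the idea of a Newton iteration which turns a perturbation into a relatively bounded one. Unbounded perturbations of gapped product states were treated in~\cite{Yar06}. Our observation is that the iteration only needs a gap in the fully polarized sector, where there are no spin waves, and that the symmetry extends it to the other sectors.

\medskip

The main theorem is stated and proved in Section~\ref{sec:ferro}. We rewrite the continuous model exactly as a lattice model with infinite-dimensional sites, and extract the leading exchange process by a local Schrieffer--Wolff transformation~\cite{DFFR96,BDL11}. This process is the rotation of three electrons around a hexagon. The physical mechanism is thus that of Thouless, and magnetism on honeycomb lattices with a sublattice offset is a familiar theme in the physics of moir\'e materials, see e.g.~\cite{DCZF21}.

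\section{Description of the physical system}
\label{sec:system}

\subsection{Electrostatics between two electrodes}

As in~\cite{CGP26}, let $I_L:=(-L/2,L/2)$ and $S_L:=\R^2\times I_L$, with points denoted by $y=(x,z)$. The electrodes are the planes $z=\pm L/2$. We use atomic units and take the permittivity equal to $1$; any other constant value amounts to a change of units. Two unit charges interact through the Green's function $\cG$, which solves $-\Delta\cG(\cdot,y')=4\pi\delta_{y'}$ and vanishes on $\partial S_L$. The gate voltage $v_0>0$ adds the potential $v_0z/L$. The insulating layers confine the electrons to a thinner slab $S_d$, with $0<d<L$.

The maximum principle and the expansion of $\cG$ in Bessel functions~\cite[Section~3.3]{CGP26} give, for every $m<\pi/L$,
\begin{equation}\label{eq:G_upper}
0<\cG(y,y')\le \frac{\min\{1,\,C_m\re^{-m|x-x'|}\}}{|y-y'|}.
\end{equation}
Since $\cG$ is positive and $\cG-|y-y'|^{-1}$ is smooth away from the electrodes, we also have
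\begin{equation}\label{eq:G_lower}
\cG(y,y')\ge \frac{c}{|y-y'|}\qquad\text{for } y,y'\in S_d \text{ with } |x-x'|\le1 .
\end{equation}

\subsection{The honeycomb bilayer}

Let $\LL$ be the triangular lattice with spacing $\sqrt3$, and let $\mathbf e$ be a unit vector such that $\LL\cup(\LL+\mathbf e)$ is a honeycomb lattice with bonds of length $1$. Fix $0<z_0<d/2$ and $Z>0$. The cell $i\in\LL$ contains two point nuclei of charge $Z$, a lower one at $(\ell i,-z_0)$ and an upper one at $(\ell(i+\mathbf e),z_0)$. The bond length $\ell$ will be large.

A sample consists of $n\times n$ cells with periodic boundary conditions, where $n\ge20$. We set $\Lambda:=\LL/n\LL$ and $\Sigma:=(\R^2/n\ell\LL)\times I_d$. The sets of lower and upper nuclei are $\cR_-$ and $\cR_+$, and the nucleus $a\in\cR:=\cR_-\cup\cR_+$ sits at $y_a=(x_a,\pm z_0)$. We write $a\sim a'$ for neighbors in the honeycomb lattice, and $\langle ij\rangle$ for the bonds of the triangular lattice $\Lambda$. The graph distance on $\Lambda$ is $|i-j|$, its closed balls are $B(i,r)$, and in the expressions $|a-i|$ and $|a-a'|$ a nucleus stands for its cell.

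\subsection{The many-body Hamiltonian}

On $\Sigma$, we keep the notation $\cG$ for the periodized Green's function and $|y-y'|$ for the distance. The exponential bound in~\eqref{eq:G_upper} and the bound~\eqref{eq:G_lower} remain true. The Hamiltonian of $N$ electrons is
\begin{equation}\label{eq:HN}
\boxed{H_N:=\sum_{q=1}^N h_q+\sum_{1\le q<q'\le N}\cG(y_q,y_{q'}),\qquad h:=-\frac12\Delta+v_\perp(z)+\frac{v_0z}{L}-Z\sum_{a\in\cR}\cG(\cdot,y_a).}
\end{equation}
It acts on $\bigwedge^NL^2(\Sigma;\CC^2)$, with Dirichlet conditions at $z=\pm d/2$. Here $v_\perp$ is any fixed bounded even function, for instance zero, or the interaction of an electron with its own image charges. The spin variables do not appear in~\eqref{eq:HN}.

Throughout, $c$ and $C$ are positive constants which may depend on $Z,L,d,z_0,v_\perp$, but never on $n$, $\ell$ or $v_0$.

\section{Encapsulated atoms}
\label{sec:atoms}

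\subsection{A single nucleus}

Let $(\mu_\perp,\varphi_\perp)$ be the first Dirichlet eigenpair of $-\frac12\partial_z^2+v_\perp$ on $I_d$. On $L^2(S_d)$, consider
\[
h^0:=-\tfrac12\Delta+v_\perp,\qquad h^\pm:=h^0-Z\cG\big(\cdot,(0,\pm z_0)\big).
\]
The operators $h^\pm$ are exchanged by the reflection $z\mapsto-z$, and their essential spectrum starts at $\mu_\perp$. An attractive potential always binds in two dimensions~\cite{Sim76}. Using trial functions $f(x)\varphi_\perp(z)$, we see that $h^\pm$ has a simple lowest eigenvalue
\[
\mu=\mu_\perp-\kappa^2/2,\qquad\kappa>0 .
\]
The normalized eigenfunctions $\varphi^\pm>0$ are radial in $x$. Since $\cG(y,(0,\pm z_0))\le|x|^{-1}$ and $-\frac12\Delta_x-Z|x|^{-1}\ge-2Z^2$ on $\R^2$, we have $\kappa\le2Z$. We define the {\bf tunneling amplitude} and the {\bf level offset} by
\begin{equation}\label{eq:t_omega}
t:=Z\int_{S_d}\varphi^-(x+\ell\mathbf e,z)\,\cG\big(y,(0,z_0)\big)\,\varphi^+(y)\,\rd y,
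\qquad
\omega:=\frac{2v_0}{L}\int_{S_d}z\,|\varphi^+|^2 .
\end{equation}

\begin{lemma}\label{lem:atom}
The ratio $\omega/v_0$ is a positive constant. For all $\kappa'<\kappa$ we have $\re^{\kappa'|x|}\varphi^\pm\in H^1_0(S_d)$, and, for $\ell$ large,
\[
c\,\ell^{-1/2}\re^{-\kappa\ell}\le t\le C_{\kappa'}\re^{-\kappa'\ell}.
\]
\end{lemma}

\begin{proof}
The decay of $\varphi^\pm$ is Agmon's estimate. With~\eqref{eq:G_upper} and Hardy's inequality, it gives the upper bound on $t$. On $\{|x|>1\}$, the function $K_0(\kappa|x|)\varphi_\perp(z)$ solves $(h^0-\mu)f=0$, and $\varphi^-$ is a supersolution. By Hopf's lemma, $\varphi^-\ge cK_0(\kappa|x|)\varphi_\perp$ for $|x|=1$. As $h^0-\mu\ge\kappa^2/2$, the maximum principle extends this to $|x|\ge1$, whence the lower bound on $t$.

On the half-slab $\{z>0\}$, the function $\varphi^+-\varphi^-$ satisfies Dirichlet conditions and
\[
(h^--\mu)(\varphi^+-\varphi^-)=Z\big[\cG(\cdot,(0,z_0))-\cG(\cdot,(0,-z_0))\big]\varphi^+ .
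\]
The bracket is the Green's function of the upper half of $S_L$, so it is positive. The Dirichlet realization of $h^-$ on the half-slab has its spectrum strictly above $\mu$. Hence $\varphi^+(x,z)>\varphi^+(x,-z)$ for $z>0$, and $\omega>0$.
\end{proof}

\subsection{Orthonormal orbitals}

From now on, we assume that the electrostatic interaction decays faster than the tunneling amplitude, that is
\begin{equation}\label{eq:screening}
\kappa<\pi/L .
\end{equation}
This holds as soon as $ZL<\pi/2$. We fix $m$ and $\kappa'$ with $\kappa<m<\min\{\pi/L,3\kappa/2\}$ and $2m/3<\kappa'<\kappa$. Let $O_i:=\{|x-\ell i|<2\ell\}\times I_d$. These cylinders cover $\Sigma$.

\begin{lemma}\label{lem:orbitals}
Let $\ell$ be large and $\omega\le\re^{-\kappa\ell/2}$. There is a real orthonormal family $(w_a)_{a\in\cR}$ in the domain of $h$ such that
\begin{align}
&\|w_a\|_{H^1(O_i)}\le C\re^{-|a-i|},\qquad \|(h-\mu)w_a\|_{L^2}\le C(\re^{-m\ell/2}+\omega),\label{eq:w_decay}\\
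&\langle w_{a'},(h-\mu)w_a\rangle=\pm\frac\omega2\delta_{aa'}-t\,\one_{a\sim a'}+O(\re^{-m\ell})\qquad(a\in\cR_\pm),\label{eq:w_matrix}\\
&\iint\cG(y,y')\,w_a(y)^2w_{a'}(y')^2\,\rd y\,\rd y'\le C\re^{-m\ell}\qquad(a\ne a').\label{eq:w_coulomb}
\end{align}
If $P^\perp$ is the projector on the orthogonal complement of this family, then
\begin{equation}\label{eq:w_gap}
\langle f,(h-\mu)f\rangle\ge c\|f\|_{H^1}^2\qquad\text{for all } f=P^\perp f\in H^1_0(\Sigma).
\end{equation}
Finally, if $f_a$ is the indicator function of $\{|x-x_a|<1/2\}\times I_d$, the matrix $\big(\langle f_a,w_{a'}\rangle^2\big)_{a,a'}$ has an inverse of norm at most $C$.
\end{lemma}

\begin{proof}
We first work in the infinite crystal. Let $\varphi_a$ be the translate of $\varphi^\pm$ centered at $a$, and $\cV_a:=-Z\cG(\cdot,y_a)$. For $v_0=0$, we have $(h-\mu)\varphi_a=\sum_{a''\ne a}\cV_{a''}\varphi_a$. Lemma~\ref{lem:atom}, \eqref{eq:G_upper} and Hardy's inequality yield
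\begin{align*}
\langle\varphi_a,\varphi_{a'}\rangle+\|\cV_{a'}\varphi_a\|_{L^2}&\le C\re^{-\kappa'|x_a-x_{a'}|},\\
|\langle\varphi_{a'},\cV_{a''}\varphi_a\rangle|&\le C\sup_x\re^{-\kappa'|x-x_a|-\kappa'|x-x_{a'}|-m|x-x_{a''}|}.
\end{align*}
If $a'=a$, the supremum equals $\re^{-m|x_a-x_{a''}|}$. In general it is at most $\re^{-\kappa's}$, where $s$ is half the perimeter of the triangle $x_ax_{a'}x_{a''}$. For $a',a''\ne a$, we have $s\ge3\ell/2$ unless $a''=a'\sim a$, in which case the matrix element is $-t$. All these bounds are summable over the lattice, so they pass to the periodized functions, still denoted by $\varphi_a$. Adding the potential $v_0z/L$, we obtain~\eqref{eq:w_decay} and~\eqref{eq:w_matrix} for the $\varphi_a$. The bound~\eqref{eq:w_coulomb} for the $\varphi_a$ follows from~\eqref{eq:G_upper} and $m<2\kappa'$.

The Gram matrix $\Gamma$ of the $\varphi_a$ is $1+O(\re^{-\kappa'\ell})$ for the algebra norm $\sup_a\sum_{a'}\re^{|a-a'|}|\Gamma_{aa'}|$. The same is then true of $\Gamma^{-1/2}$, and we set $w_a:=\sum_{a'}(\Gamma^{-1/2})_{aa'}\varphi_{a'}$. This preserves~\eqref{eq:w_decay}. It changes the left side of~\eqref{eq:w_matrix} by $O(\re^{-\kappa'\ell}(\re^{-\kappa'\ell}+\omega))$, and the square root of the left side of~\eqref{eq:w_coulomb} by $O(\re^{-\kappa'\ell})$. Both errors are admissible. The last matrix in the statement converges in norm to a positive multiple of the identity as $\ell\to\infty$, uniformly in $n$.

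For~\eqref{eq:w_gap}, we use the IMS formula with cut-off functions $\theta_a$, equal to $1$ for $|x-x_a|\le\ell/6$ and to $0$ for $|x-x_a|\ge\ell/3$. Away from the nuclei, $h-\mu\ge\kappa^2/2-o(1)$. Near a nucleus, we use the spectral gap of $h^\pm$. This gives
\[
\langle f,(h-\mu)f\rangle\ge(c-o(1))\|f\|^2-c\sum_a|\langle\theta_a\varphi_a,f\rangle|^2 .
\]
For $f=P^\perp f$, we may replace $\theta_a\varphi_a$ by $(\theta_a-1)\varphi_a$. The Gram matrix of these functions has norm $o(1)$ by Schur's test, so the right side is at least $c\|f\|^2/2$. It remains to combine this with the uniform bound $h-\mu\ge-\frac14\Delta-C$.
\end{proof}

\section{Stability of saturated ferromagnetism}
\label{sec:stability}

This section is independent of the previous one, and its constants are universal.

\subsection{Local invariant forms}
\label{ssec:forms}

Attach a separable Hilbert space $\mathfrak h_i$ to each $i\in\Lambda$. For $X\subset\Lambda$, let $\cF_X$ be the fermionic Fock space over $\bigoplus_{i\in X}\mathfrak h_i\otimes\CC^2$. We call an operator or a form {\bf invariant} if it commutes with the particle number and with spin rotations. An invariant operator on $\cF_X$ is identified with an operator on $\cF_\Lambda\simeq\cF_X\otimes\cF_{\Lambda\setminus X}$, said to be supported in $X$. Invariant operators with disjoint supports commute.

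We are given invariant self-adjoint operators $M_i\ge0$ on $\cF_{\{i\}}$. We assume that $\ker M_i\simeq\CC^2$ consists of the states of one electron in one distinguished orbital, and that $M_i\ge1-\pi_i$, where $\pi_i$ projects on $\ker M_i$. A site where $\pi_i=0$ is called a {\bf defect}. We set $M_X:=\sum_{i\in X}M_i$ and $M:=M_\Lambda$. On $\ker M_X\simeq(\CC^2)^{\otimes X}$, let $\sigma_{ij}$ exchange the spins $i$ and $j$, and put
\[
\cJ:=\sum_{\langle ij\rangle}\pi_i\pi_j(1-\sigma_{ij}).
\]
Let $\cS_X\subset\ker M_X$ be the multiplet of spin $|X|/2$, and $\Omega_X\in\cS_X$ the vector with all spins up. The {\bf polarized sector} $\cP_X\subset\cF_X$ consists of all the states of $|X|$ electrons with spin up. It is preserved by invariant operators, $\cP_X\cap\ker M_X=\CC\,\Omega_X$, and $\cJ=0$ on $\cP_\Lambda$. We write $\Omega:=\Omega_\Lambda$.

For $r\ge1$, we denote by $\cL(r,\delta)$ the set of sums $A=\sum_{i\in\Lambda}A_i$, where $A_i$ is a symmetric invariant form supported in $B(i,r)$ and
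\[
\pm A_i\le\delta\,(1+M_{B(i,r)}).
\]
Forms are viewed as maps from the form domain to its dual. We write $A\in\cL_0(r,\delta)$ if in addition each $A_i$ annihilates $\cS_{B(i,r)}$. By invariance, it suffices that $A_i\Omega=0$. Both classes increase with $r$ and $\delta$.

\begin{lemma}\label{lem:relative}
If $W\in\cL_0(r,\delta)$, then $\pm W\le C\delta r^7(M+\cJ)$.
\end{lemma}

\begin{proof}
Let $B=B(i,r)$, and let $\pi_B$ and $s_B$ project on $\ker M_B$ and $\cS_B$. Since $W_is_B=0$,
\[
\pm W_i\le\delta(1-s_B+M_B)\le\delta(\pi_B-s_B+2M_B).
\]
On the states of $\ker M_B$ with total spin $S$, the sum of $1-\sigma_{jj'}$ over all pairs in $B$ equals $\frac{|B|}2(\frac{|B|}2+1)-S(S+1)$. It is therefore at least $1-s_B$. Each $\sigma_{jj'}$ is a product of at most $4r$ transpositions along bonds of $B$, each bond being used at most twice. The triangle and Cauchy--Schwarz inequalities then bound $1-\sigma_{jj'}$ by $8r$ times the sum of $1-\sigma$ over the bonds of $B$. There are $O(r^4)$ pairs, and each bond lies in $O(r^2)$ balls.
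\end{proof}

The symmetry enters through the following construction. Any $\xi\in\cP_X$ is a highest-weight vector of spin $|X|/2$. Hence there is a unique invariant operator $\widehat\xi$ on $\cF_X$ such that
\[
\widehat\xi\,\Omega_X=\xi,\qquad\widehat\xi=0\ \text{ on }\cS_X^\perp .
\]
By Schur's lemma, $\|(1+M_X)^{s}\widehat\xi\,\|=\|(1+M_X)^{s}\xi\|$ for all $s$. With $s=-1/2$, this defines $\widehat\xi$ as a form when $\xi$ only belongs to the dual of the form domain.

\subsection{The stability theorem}

\begin{theorem}\label{th:stability}
There is a universal constant $r_*$ with the following property. Let $r_0\ge r_*$ and $1\le\beta\le r_0^{1/10}$. Assume that
\[
W\in\cL_0(r_0,\beta),\qquad \beta^{-1}M\le W\le\beta M\quad\text{on }\cP_\Lambda .
\]
Let $R\in\cL(r_0,r_0^{-400})$, and let $V_s\in\cL(s,\re^{-\sqrt s})$ for all integers $s>r_0$. Then there are $E\in\R$ and an invariant unitary $U$, mapping the form domain of $M$ onto itself, such that on the whole Fock space
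\begin{equation}\label{eq:stability}
\pm\Big(U^*\Big(W+R+\sum_{s>r_0}V_s\Big)U-E-W\Big)\le r_0^{-380}\,(M+\cJ).
\end{equation}
\end{theorem}

The right side of~\eqref{eq:stability} contains no constant term, and vanishes on $\cS_\Lambda$.

\begin{proof}
Steps 1 to 3 describe one iteration. In these steps, $r\ge r_0$, $\delta:=r^{-400}$, $r':=r^{3/2}$, and we assume that
\begin{equation}\label{eq:induction}
W\in\cL_0(r,2\beta),\qquad(2\beta)^{-1}M\le W\le2\beta M\ \text{ on }\cP_\Lambda,\qquad R\in\cL(r,\delta).
\end{equation}
We set $\rho:=r'/(20q)$, where $q$ is a universal integer specified in Step 2.

\step{Step 1: The linearized equation.}
Fix $i$ and write $R_i\Omega=e_i\Omega+\eta_i$ with $\eta_i\perp\Omega$. Then $\eta_i$ is polarized, its defects lie in $B(i,r)$, and $\|M^{-1/2}\eta_i\|\le\sqrt2\,\delta$. On $\cP_\Lambda\ominus\Omega$, the operator $\widetilde W:=M^{-1/2}WM^{-1/2}$ lies between $(2\beta)^{-1}$ and $2\beta$. The equation $W\xi=-\eta_i$ thus has a solution $\xi\perp\Omega$ with $\|M^{1/2}\xi\|\le C\beta\delta$.

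On $\cP_\Lambda\ominus\Omega$, let $\mathsf d$ be the distance from $i$ to the farthest defect. It commutes with $M$. A polarized state with no defect in $B(j,r)$ is annihilated by $W_j$. As $W_j$ is symmetric, it only connects two sets of defects which both meet $B(j,r)$ and agree outside of it. So $\widetilde W$ changes $\mathsf d$ by at most $2r$. As for band matrices~\cite{DMS84}, the series $\widetilde W^{-1}=(2\beta)^{-1}\sum_k(1-\widetilde W/2\beta)^k$ gives
\[
\|M^{1/2}\one(\mathsf d>\rho)\xi\|\le C\beta\delta\Big(1-\frac1{4\beta^2}\Big)^{(\rho-r)/2r}\le C\re^{-cr^{3/10}} .
\]
Let $\xi_i:=\one(\mathsf d\le\rho)\xi$. This vector coincides with $\Omega$ outside $B(i,\rho)$, and we regard it as an element of $\cP_{B(i,\rho)}$. The residual $\eta_i':=\eta_i+W\xi_i$ is orthogonal to $\Omega$, has its defects in $B(i,\rho+2r)$, and satisfies
\begin{equation}\label{eq:residual}
\|M^{-1/2}\eta_i'\|\le C\beta\,\re^{-cr^{3/10}} .
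\end{equation}

\step{Step 2: A unitary of bounded depth.}
The operator $S_i:=\widehat{\xi_i}-\widehat{\xi_i}^{\,*}$ is invariant, anti-self-adjoint and supported in $B:=B(i,\rho)$. It satisfies $S_i\Omega=\xi_i$ and $\|(1+M_B)^{1/2}S_i\|\le C\beta\delta$. For $X\supset B$, it commutes with $M_{X\setminus B}$, so that
\begin{equation}\label{eq:S_bound}
\|(1+M_X)^{1/2}S_i(1+M_X)^{-1/2}\|\le C\beta\delta .
\end{equation}
Choose a maximal subset of $\Lambda$ whose points are at mutual distance larger than $\rho$, and assign each site to a nearest point $j$ of this subset. Let $S^{(j)}$ be the sum of the $S_i$ assigned to $j$. It is supported in $B(j,2\rho)$, and obeys~\eqref{eq:S_bound} with right side $C\rho^2\beta\delta\le r^4\delta$ for $X\supset B(j,2\rho)$. Each of these balls meets a bounded number of the others, so they split into a universal number $q$ of families of disjoint balls. We call $\re^{S^{(j)}}$ a gate, and the product of the gates of one family a layer. Let $u$ be the product of the $q$ layers. Conjugation by $u$ enlarges supports by a distance at most $4q\rho=r'/5$.

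\step{Step 3: The transformed Hamiltonian.}
In $u^*W_ju$ and $u^*R_ju$, all the gates cancel except for a bounded number, which are supported in $B(j,r')$. We expand those in the operator norm of the form domain of $M_{B(j,r')}$, and obtain
\[
u^*(W+R)u=W+\sum_iA_i+R'',\qquad A_i:=R_i+[W,S_i],\qquad R''\in\cL(r',C\beta r^8\delta^2).
\]
Only $O(\rho^2)$ terms of $W$ contribute to $[W,S_i]$. Thus $A_i$ is supported in $B':=B(i,\rho+2r)$, and $\pm A_i\le Cr^3\beta^2\delta(1+M_{B'})$. Since $W\Omega=0$, we have $A_i\Omega=e_i\Omega+\eta_i'$. We view $\eta_i'$ as a polarized vector over $B'$, and set
\[
W_i':=A_i-e_i-\widehat{\eta_i'}-\widehat{\eta_i'}^{\,*},\qquad\text{so that}\qquad W_i'\Omega=0 .
\]
Adding the terms $\widehat{\eta_i'}+\widehat{\eta_i'}^{\,*}$ to $R''$ and using~\eqref{eq:residual}, we find, for $r_*$ large,
\begin{equation}\label{eq:one_step}
u^*(W+R)u=\sum_ie_i+W+W'+R',\qquad W'\in\cL_0(r',r^4\delta),\quad R'\in\cL\big(r',\tfrac12(r')^{-400}\big).
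\end{equation}
Lemma~\ref{lem:relative} gives
\begin{equation}\label{eq:increment}
\pm W'\le r^{-385}(M+\cJ).
\end{equation}

\step{Step 4: Iteration.}
Set $r_{k+1}:=r_k^{3/2}$. At stage $k\ge0$ we apply~\eqref{eq:one_step} with $r=r_k$, call $u_k$ the resulting unitary, set $U_k:=u_0\cdots u_k$, and replace $W$ by $W+W'$. By~\eqref{eq:one_step}, \eqref{eq:increment}, and because $\cJ=0$ on $\cP_\Lambda$, the conditions on $W$ in~\eqref{eq:induction} hold at all stages.

At the end of stage $k$, we add to $R'$ those terms $U_k^*V_sU_k$ with $s\le r_{k+1}/2$ which have not been included before. They all have $s>r_k/2$. Conjugation by $U_k$ enlarges supports by at most $r_{k+1}/4$. A gate $g$ supported in $B$ satisfies $g^*(1+M_B)g\le2(1+M_B)$. Hence a layer maps $|X|+M_X$ to at most $3(|X'|+M_{X'})$, where $X'$ is the union of $X$ and of the supports of the gates which meet $X$. Since $3^{q(k+1)}\le r_{k+1}$, we get $U_k^*V_sU_k\in\cL(r_{k+1},Cr_{k+1}^3\re^{-\sqrt s})$. These bounds add up to less than $\frac12r_{k+1}^{-400}$, so~\eqref{eq:induction} holds with $r=r_{k+1}$.

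For fixed $\Lambda$, the norms of $u_k-1$ and $u_k^*-1$ on the form domain of $M$ are summable, so $U_k$ converges to a unitary $U$ as in the statement. The constants converge and the remainders tend to zero as forms. Summing~\eqref{eq:increment} over all stages gives~\eqref{eq:stability}.
\end{proof}

\section{Ferromagnetism of the encapsulated honeycomb bilayer}
\label{sec:ferro}

We take the atomic level $\mu$ as chemical potential, and consider on Fock space
\[
\HH:=\bigoplus_{N\ge0}(H_N-\mu N).
\]
Since $\cG\ge0$ and $h$ has compact resolvent, $\HH$ is bounded from below and has discrete spectrum $E_0\le E_1\le\cdots$, counted with multiplicity. We compare it with the spin-$\frac12$ Heisenberg ferromagnet on $\Lambda$,
\[
\boxed{H^{\rm Heis}:=J\sum_{\langle ij\rangle}\Big(\frac14-\mathbf S_i\cdot\mathbf S_j\Big),\qquad J:=\frac{12\,t^6}{\omega^5},}
\]
where $t$ and $\omega$ are defined in~\eqref{eq:t_omega}. Its eigenvalues are denoted by $0=\lambda_0\le\lambda_1\le\cdots$, with $\lambda_j:=+\infty$ for $j\ge2^{|\Lambda|}$.

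\begin{theorem}\label{th:main}
Assume~\eqref{eq:screening}, for instance $ZL<\pi/2$. There exist $p,\alpha,\ell_0>0$ such that the following holds for all $\ell\ge\ell_0$, all gate voltages with
\begin{equation}\label{eq:window}
\ell^p\,t\le\omega\le\re^{\alpha\ell}\,t,
\end{equation}
and all sample sizes $n\ge20$.
\begin{enumerate}
\item The ground states of $\HH$ have $N=n^2$ electrons and total spin $N/2$, and they form a single multiplet, of dimension $N+1$. In particular, every ground state of $H_N$ with one electron per cell has maximal total spin.
\item With $\varepsilon:=t/\omega$, we have for all $j\ge0$
\[
(1-\sqrt\varepsilon)\min\Big\{\lambda_j,\frac\omega4\Big\}\le\min\Big\{E_j-E_0,\frac\omega4\Big\}\le(1+\sqrt\varepsilon)\min\Big\{\lambda_j,\frac\omega4\Big\}.
\]
\end{enumerate}
\end{theorem}

By Lemma~\ref{lem:atom}, condition~\eqref{eq:window} defines a non-empty interval of voltages $v_0$ for $\ell$ large. This interval does not depend on $n$, so one can let $n\to\infty$ with all physical parameters fixed. The spontaneous magnetization per cell is then exactly $1/2$. Since the error in the second statement is relative, it also describes the longest spin waves, whose energy is of order $Jn^{-2}$.

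\begin{proof}[Proof of Theorem~\ref{th:main}]
We set $\sigma:=(m-\kappa)/3$ and $\alpha:=\sigma/8$, and choose $p$ in the last step. For $\ell$ large, \eqref{eq:window} implies $t\le\omega\le\re^{-\kappa\ell/2}$, so Lemma~\ref{lem:orbitals} applies. The letter $E$ denotes real numbers, which may depend on all parameters and change from line to line.

\step{Step 1: An exact lattice representation.}
Choose smooth functions $\chi_i(x)$ supported in $\{|x-\ell i|<2\ell\}$, with $\sum_i\chi_i^2=1$ and $|\nabla\chi_i|\le C$. Let $\mathfrak h_i:=\CC^2\oplus L^2(O_i)$, where $\CC^2$ labels the two nuclei of the cell. The map
\[
\mathcal I:L^2(\Sigma)\to\bigoplus_i\mathfrak h_i,\qquad\mathcal If:=\big((\langle w_a,f\rangle)_a,\ (\chi_iP^\perp f)_i\big)
\]
is an isometry, and $\mathcal I$ and $\mathcal I^*$ are bounded between the corresponding $H^1_0$ spaces. Accordingly, $\cF_\Lambda$ is the tensor product of the physical Fock space and of an auxiliary one, built on the orthogonal complement of the range of $\mathcal I$.

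Let $c_a$ and $b_i(y)$ be the annihilation operators on the two summands of $\mathfrak h_i$, and $b_i(g):=\int\overline g\,b_i$. Spin indices are omitted, and are summed over in all quadratic forms. The physical annihilation field is
\begin{equation}\label{eq:field}
\psi=\sum_aw_ac_a+\psi^\perp,\qquad\psi^\perp:=P^\perp\sum_i\chi_ib_i=\sum_i\Big(\chi_ib_i-\sum_aw_a\,b_i(\chi_iw_a)\Big),
\end{equation}
and the fields $b_i-\chi_i\psi^\perp$ annihilate the auxiliary particles. For a Fock-space valued function $F(y,y')$, set $\|F\|_\cG^2:=\iint\cG\|F\|^2$ and $\|F\|_{\rm C}^2:=\iint|y-y'|^{-1}\|F\|^2$. In a product of two fields, the first is evaluated at $y$ and the second at $y'$. We define $\widetilde\HH:=\HH\otimes1+Y^{\rm aux}$, where
\[
Y^{\rm aux}[\Psi]:=\sum_i\big\|(b_i-\chi_i\psi^\perp)\Psi\big\|_{H^1}^2+\sum_i\big\|\big(b_ib_i-(\chi_i\psi^\perp)(\chi_i\psi^\perp)\big)\Psi\big\|_{\rm C}^2 .
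\]
The form $Y^{\rm aux}$ vanishes on states without auxiliary particles, and dominates the number of these particles. So $\widetilde\HH$ is the direct sum of $\HH$ and of a form bounded from below by $E_0+1$. It suffices to prove the theorem for $\widetilde\HH$.

Let $n_a$ be the occupation number of the orbital $a$, and $D_a:=n_{a\uparrow}n_{a\downarrow}$. For the cell $i$, with nuclei $a_\pm\in\cR_\pm$, let $D_i:=D_{a_-}+D_{a_+}$, let $\nu_i$ be the number of particles in $L^2(O_i)$, and set
\[
K_i:=\tfrac12\one(n_{a_-}=0)+\tfrac12\one(n_{a_+}=1),\qquad
k_i[\Psi]:=\|b_i\Psi\|_{H^1_0(O_i)}^2+\|b_ib_i\Psi\|_{\rm C}^2+\langle\Psi,D_i\Psi\rangle .
\]
We write $K$, $D$ and $k$ for the sums over $\Lambda$, and $k_X$ for the sum over $X$. The operators
\[
M_i:=2K_i+\omega^{-1}k_i
\]
satisfy the assumptions of Section~\ref{ssec:forms}, the distinguished orbital being $a_-$. In each sector of fixed particle number, the form domain of $M$ is that of the kinetic energy.

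\step{Step 2: Decomposition into local terms.}
Split $\psi\psi=A^{\rm lo}+A^{\rm hi}$, with $A^{\rm lo}:=\sum_{a\ne a'}w_a(y)w_{a'}(y')c_ac_{a'}$. Then
\begin{equation}\label{eq:split}
\widetilde\HH=\sum_{a,a'}\langle w_a,(h-\mu)w_{a'}\rangle\,c_a^*c_{a'}+Y+Y',
\end{equation}
where
\begin{align*}
Y[\Psi]&:=\langle\psi^\perp\Psi,(h-\mu)\psi^\perp\Psi\rangle+\tfrac12\|A^{\rm hi}\Psi\|_\cG^2+Y^{\rm aux}[\Psi],\\
Y'[\Psi]&:=2\operatorname{Re}\sum_a\big\langle c_a\Psi,\psi^\perp\big((h-\mu)w_a\big)\Psi\big\rangle+\tfrac12\|A^{\rm lo}\Psi\|_\cG^2+\operatorname{Re}\langle A^{\rm lo}\Psi,A^{\rm hi}\Psi\rangle_\cG .
\end{align*}
An {\bf elementary field} of the cell $i$ is either $f(y)b_i(y)$ with $|f|\le1$ (first kind), or $f(y)\mathsf c$ with $\|f\|_{H^1_0}\le1$, where $\mathsf c$ is $c_{a_\pm}$ or $b_i(g)$ with $\|g\|_{L^2}\le1$ (second kind).

\begin{lemma}\label{lem:pair}
Let $\phi,\phi'$ be elementary fields of the cells $i,j$, which are not built on two operators $c_a,c_{a'}$ with $a\ne a'$. Then $\|\phi\phi'\Psi\|_{\rm C}^2\le C\ell\,\langle k_i+k_j\rangle_\Psi$. If one of them is of the second kind, then $\|\phi\phi'\Psi\|_{\rm C}^2\le C\langle\nu_i+\nu_j+D_i\rangle_\Psi$.
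\end{lemma}

\begin{proof}
The second bound follows from $\|\mathsf c\|\le1$, from $\|c_{a\uparrow}c_{a\downarrow}\Psi\|^2=\langle D_a\rangle_\Psi$, and from Hardy's inequality $\sup_{y'}\int|f(y)|^2|y-y'|^{-1}\rd y\le C$. Suppose now that both fields are of the first kind. For $i=j$, we use the definition of $k_i$. For $i\ne j$, we must bound the mutual Coulomb energy of the particles of $O_i$ and $O_j$. If these sets are at distance at least $\ell$, it is at most $\nu_i\nu_j$, and $\nu_i^2\le C\ell k_i$. Otherwise $O_i\cup O_j$ embeds isometrically in $\R^3$, and we use the stability of matter~\cite[Chapter~7]{LS10}: for $\nu$ spin-$\frac12$ fermions and arbitrary points $y_1',\dots,y'_{\nu'}$,
\[
\sum_{q,q'}\frac1{|y_q-y_{q'}'|}\le\sum_q(-\Delta_{y_q})+\sum_{q<q'}\frac1{|y_q-y_{q'}|}+\sum_{q<q'}\frac1{|y_q'-y_{q'}'|}+C(\nu+\nu').
\]
Taking for $y_q$ and $y'_{q'}$ the particles of $O_i$ and $O_j$, the right side is at most $C(k_i+k_j)$.
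\end{proof}

We insert~\eqref{eq:field} in $Y$ and $Y'$, and $\sum_j\chi_j^2=1$ in each integration variable. This expresses both forms as sums of invariant terms, quadratic or quartic in elementary fields, each indexed by a bounded number of cells. By~\eqref{eq:G_upper} and~\eqref{eq:w_decay}, the coefficient of a term decays exponentially with the diameter of its set of indices. We take real parts, and group the terms according to their first index $i$ and their diameter $s$. The products excluded in Lemma~\ref{lem:pair} do not occur in $Y$. This lemma and the Cauchy--Schwarz inequality therefore give
\begin{equation}\label{eq:Y_local}
Y=\sum_i\sum_{s\ge0}Y_{i,s},\qquad\pm Y_{i,s}\le C\ell\,\re^{-cs}k_{B(i,s)},
\end{equation}
with $Y_{i,s}$ supported in $B(i,s)$. The other two terms of~\eqref{eq:split} have such a decomposition with $1+k_{B(i,s)}$ in place of $k_{B(i,s)}$. Let $Y^\flat$ be the part of~\eqref{eq:Y_local} with $s\le\ell^2$.

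Let $\tau_{aa'}:=\sum_{\varsigma=\uparrow,\downarrow}(1-n_{a,-\varsigma})c_{a\varsigma}^*c_{a'\varsigma}(1-n_{a',-\varsigma})$. This operator moves an electron from a singly occupied orbital $a'$ to an empty orbital $a$, and we call it a {\bf hop} if $a\sim a'$. Hops commute with every $k_i$. Let $T$ be minus the sum of all hops. By~\eqref{eq:w_matrix}, the first sum in~\eqref{eq:split} equals $E+\omega K+tT$, up to three kinds of terms: multiples of $\omega D_a$, tunneling terms of size $t\le\omega$ with a factor $D_a$ on the left or on the right, and terms of size $O(\re^{-m\ell})$.

Consider these errors together with $Y'$. By~\eqref{eq:w_decay}, \eqref{eq:w_coulomb} and Lemma~\ref{lem:pair}, their terms with first index $i$ and diameter at most $\ell^2$ add up to at most
\[
\ell^C\Big(\re^{-m\ell}\|\Psi\|^2+(\re^{-m\ell/2}+\omega)\,\|\Psi\|\,\big\|k_{B(i,\ell^2)}^{1/2}\Psi\big\|\Big)
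\]
in absolute value. We divide by $\omega$ and use $k_X\le\omega M_X$. As $c\,\ell^{-1/2}\re^{-\kappa\ell}\le\omega\le\re^{-\kappa\ell/2}$, we have
\[
\ell^C\big(\re^{-m\ell}\omega^{-1}+\re^{-m\ell/2}\omega^{-1/2}+\omega^{1/2}\big)\le\re^{-\sigma\ell}.
\]
For $s>\ell^2$, the factor $\omega^{-1}\le\re^{C\ell}$ is absorbed by $\re^{-cs}$. We conclude that
\begin{equation}\label{eq:reduction}
\omega^{-1}\widetilde\HH=E+K+\varepsilon T+\omega^{-1}Y^\flat+R+\sum_{s>\ell^2}V_s,\qquad R\in\cL(\ell^2,\re^{-\sigma\ell}),\quad V_s\in\cL(s,\re^{-cs}).
\end{equation}

\step{Step 3: Coercivity of the high-energy part.}
We claim that
\begin{equation}\label{eq:coercive}
Y^\flat\ge c\,\ell^{-2}k .
\end{equation}
By~\eqref{eq:Y_local}, it is enough to prove this for $Y$, whose three terms are nonnegative. First, \eqref{eq:w_gap} and the definition of $Y^{\rm aux}$ give
\[
\|\psi^\perp\Psi\|_{H^1}^2+\sum_i\|b_i\Psi\|_{H^1}^2\le CY[\Psi].
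\]

Next, we integrate the $\uparrow\downarrow$ component of $A^{\rm hi}\Psi$ against $f_a(y)f_a(y')$, with $f_a$ as in Lemma~\ref{lem:orbitals}. By~\eqref{eq:G_lower}, the squared norms of the resulting vectors add up to at most $CY[\Psi]$. The vector indexed by $a$ is $\sum_{a'}\langle f_a,w_{a'}\rangle^2c_{a'\uparrow}c_{a'\downarrow}\Psi$, plus bounded operators applied to $\psi^\perp(f_a)\Psi$. Moreover $\sum_a\|\psi^\perp(f_a)\Psi\|^2\le C\|\psi^\perp\Psi\|_{L^2}^2$. The last statement of Lemma~\ref{lem:orbitals} thus gives $D\le CY$.

Every term of $A^{\rm hi}-\psi^\perp\psi^\perp$ contains a factor $c_a$. The second bound of Lemma~\ref{lem:pair} and the decomposition of Step 2 show that its squared $\cG$-norm on $\Psi$ is at most $C\langle\sum_i\nu_i+D\rangle_\Psi\le CY[\Psi]$. Hence $\|\psi^\perp\psi^\perp\Psi\|_\cG^2\le CY[\Psi]$.

Finally, any $N$ points of $\Sigma$ satisfy
\[
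\sum_{q\ne q'}\sum_i\frac{\chi_i(x_q)^2\chi_i(x_{q'})^2}{|y_q-y_{q'}|}\le C\ell^2\Big(N+\sum_{q\ne q'}\cG(y_q,y_{q'})\Big).
\]
Indeed, the pairs with $|x_q-x_{q'}|\le1$ are controlled by~\eqref{eq:G_lower}. For the others, cut the torus into pieces of diameter at most $1$ and area at least $c$, containing $N_1,N_2,\dots$ points. There are at most $C\ell^2\sum_jN_j^2$ pairs with $|x_q-x_{q'}|\le4\ell$, and $\sum_jN_j(N_j-1)$ is again controlled by~\eqref{eq:G_lower}. We apply this inequality to the reduced state of $\Psi$ on the physical modes in the range of $P^\perp$, and get $\sum_i\|(\chi_i\psi^\perp)(\chi_i\psi^\perp)\Psi\|_{\rm C}^2\le C\ell^2Y[\Psi]$. With the second term of $Y^{\rm aux}$, this bounds $\sum_i\|b_ib_i\Psi\|_{\rm C}^2$ and proves~\eqref{eq:coercive}.

\step{Step 4: The shortest exchange processes.}
We call {\bf reference configuration} the one in which the orbitals of $\cR_-$ are singly occupied and those of $\cR_+$ are empty. A sequence of hops which starts and ends there permutes the electrons. It acts as the corresponding permutation of the spins, multiplied by its signature.

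\begin{lemma}\label{lem:paths}
If such a sequence has at most six hops and induces a non-trivial permutation, then it has six hops, and it rotates the three electrons of a hexagon around this hexagon.
\end{lemma}

\begin{proof}
Each electron makes an even number of hops, so the permutation is a transposition or a $3$-cycle. In a transposition, one electron follows a path $a\to a^+\to a'$, and the other goes from $a'$ to $a$ in two or four hops. The latter cannot visit a third site of $\cR_-$, since no hop would be left to vacate that site. As $a^+$ is the only common neighbor of $a$ and $a'$, both electrons stay on the path $a,a^+,a'$, possibly extended by one bond at one end. They cannot pass each other on a path, so transpositions do not occur.

In a $3$-cycle, each of the three electrons makes two hops. Their sites form an elementary triangle of $\cR_-$, centered either on a hexagon or on a site $a^+\in\cR_+$. In the second case all three must go through $a^+$. The first one to enter it cannot leave, because its destination is still occupied.
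\end{proof}

For a hexagon $\gamma$, let $\sigma_\gamma$ be a cyclic permutation of its three spins. For spin $\frac12$, we have
\begin{equation}\label{eq:ring}
2-\sigma_\gamma-\sigma_\gamma^{-1}=\sum_{\langle ij\rangle\subset\gamma}(1-\sigma_{ij}),
\end{equation}
and $\sigma_\gamma-\sigma_\gamma^{-1}$ is a non-zero multiple of the triple product of the three spins. Each bond of $\Lambda$ belongs to exactly one hexagon. In particular, the identity and the operators $\sigma_\gamma^{\pm1}$ are linearly independent.

\step{Step 5: The effective spin Hamiltonian.}

\begin{lemma}\label{lem:SW}
There is an invariant unitary $u$, which commutes with every $k_i$ and enlarges supports by a bounded distance, such that
\[
u^*(K+\varepsilon T)u=E+W^{\rm lo}+R^{\rm lo},\qquad W^{\rm lo}\in\cL_0(C,C),\quad R^{\rm lo}\in\cL(C,C\varepsilon^7).
\]
The operator $W^{\rm lo}$ commutes with $K$ and $k$, is equal to $6\varepsilon^6\cJ$ on $\ker M$, and satisfies
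\[
W^{\rm lo}\ge K+6\varepsilon^6\cJ-C\varepsilon(K+D).
\]
\end{lemma}

\begin{proof}
All operators in this proof act on the orbitals $c_a$ only. Let $\cT_j$ be the span of the products of at most $j$ hops and of functions of the $n_a$. We remove the terms which do not commute with $K$ at the orders $\varepsilon^j$, $j=1,\dots,6$, successively. Suppose that the coefficient of $\varepsilon^j$ is a sum of self-adjoint local terms $A_i\in\cT_j$. Write $A_i=\sum_qA_{i,q}$ with $[K,A_{i,q}]=qA_{i,q}$, and set $S_i:=-\sum_{q\ne0}A_{i,q}/q$. We conjugate by the product of the unitaries $\re^{\varepsilon^jS_i}$, arranged in a bounded number of layers with disjoint supports. This does not change the lower orders, and replaces $A_i$ by $A_{i,0}$. Each conjugated local term involves a bounded number of gates, is analytic in $\varepsilon$, and has its coefficient of order $j'$ in $\cT_{j'}$. After six steps,
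\[
u^*(K+\varepsilon T)u=K+\sum_{j=1}^6\varepsilon^jQ_j+R^{\rm lo},\qquad Q_j=\sum_iQ_{j,i},
\]
with $R^{\rm lo}\in\cL(C,C\varepsilon^7)$. The terms $Q_{j,i}\in\cT_j$ have bounded range and norm, and commute with $K$.

Let $\Pi$ project on the reference configuration. By Lemma~\ref{lem:paths}, $\sum_{j\le5}\varepsilon^jQ_j$ acts on its range as a scalar $e(\varepsilon)$. We now identify $Q_6\Pi$, working with Taylor series in a fixed volume, in the sector $D=0$. We have
\[
(K+\varepsilon T)u\Pi=u\Pi\big(e(\varepsilon)+\varepsilon^6Q_6\big)+O(\varepsilon^7).
\]
Since $\Pi T\Pi=0$ and $u=1+O(\varepsilon)$, eliminating $\Pi^\perp u\Pi$ gives
\[
\big(e(\varepsilon)+\varepsilon^6Q_6\big)\Pi=-\varepsilon^2\,\Pi T\big(K+\varepsilon\Pi^\perp T\Pi^\perp-e(\varepsilon)\big)^{-1}T\Pi+O(\varepsilon^7),
\]
the inverse being taken on the range of $\Pi^\perp$. At order six, the terms containing $e(\varepsilon)$ have fewer than six hops and are scalars. Up to a scalar, $Q_6\Pi$ is thus $-\Pi T(K^{-1}\Pi^\perp T)^5\Pi$.

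Fix a hexagon and an orientation, and let $s_1,s_2,s_3\in\{0,1,2\}$ count the hops made by its three electrons. The exclusion rule says that $s_q=2$ requires $s_{q+1}\ge1$, cyclically, and $K$ is the number of entries equal to $1$. Let $F(s)$ be the sum, over the admissible paths from $(0,0,0)$ to $s$, of the product of $K^{-1}$ over the states reached after each hop. Up to cyclic shifts, the admissible intermediate states and their weights are
\[
F(1,0,0)=F(1,1,0)=F(1,1,1)=F(2,1,0)=F(2,1,1)=1,\qquad F(2,2,1)=2 .
\]
The full rotation has weight $3F(2,2,1)=6$, and its signature is $+1$. Hence
\begin{equation}\label{eq:Q6}
Q_6\Pi=\Big(E-6\sum_\gamma(\sigma_\gamma+\sigma_\gamma^{-1})\Big)\Pi .
\end{equation}

It remains to localize this identity. Let $\Pi_X$ project on the states which agree with the reference configuration in the cells of $X$. If $Q_{j,i}$ is supported in the ball $B$, it commutes with $\Pi_B$. By Lemma~\ref{lem:paths}, it is the sum of a scalar, of a combination of the operators $\Pi_\gamma\sigma_\gamma^{\pm1}$ (only if $j=6$), and of a bounded operator acting in the range of $1-\Pi_B$. Here $\Pi_\gamma$ refers to the cells of the three spins of $\gamma$. By~\eqref{eq:Q6} and linear independence, the coefficients of each $\Pi_\gamma\sigma_\gamma^{\pm1}$ add up to $-6$. We have $1-\Pi_X\le\sum_{i\in X}(2K_i+D_i)$. With~\eqref{eq:ring}, we obtain
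\[
\sum_{j=1}^6\varepsilon^jQ_j=E+6\varepsilon^6\sum_{\langle ii'\rangle}\Pi_{\{i,i'\}}(1-\sigma_{ii'})+Q',\qquad\pm Q'\le C\varepsilon(K+D).
\]
The sum over bonds is at least $\cJ$, with equality on $\ker M$. Each $Q_{j,i}$ has $\Omega$ as an eigenvector, and the eigenvalues of the $\varepsilon^jQ_{j,i}$ add up to this constant $E$. Therefore $W^{\rm lo}:=K+\sum_j\varepsilon^jQ_j-E$ has all the stated properties.
\end{proof}

\step{Step 6: Conclusion.}
We conjugate~\eqref{eq:reduction} by $u$. As $u$ commutes with the $k_i$ and the $K_i$ are bounded, $u^*M_Xu\le M_X+2|X|$. Our choice of $\alpha$ gives $\ell^C\re^{-\sigma\ell}\le\varepsilon^7$. Thus
\[
\omega^{-1}u^*\widetilde\HH u=E+W+R+\sum_{s>\ell^2}V_s,\qquad W:=W^{\rm lo}+\omega^{-1}u^*Y^\flat u,
\]
with new terms $R\in\cL(2\ell^2,C\varepsilon^7)$ and $V_s\in\cL(s,\re^{-cs})$. The bound in~\eqref{eq:Y_local} is unchanged by the conjugation, and it forces each $u^*Y_{i,s}u$ to annihilate $\ker k_{B(i,s)}$. Hence $W\in\cL_0(2\ell^2,C\ell)$. Lemma~\ref{lem:SW} and~\eqref{eq:coercive} give
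\begin{equation}\label{eq:W_lower}
W\ge\tfrac34K+c\,\ell^{-2}\omega^{-1}k+6\varepsilon^6\cJ\ge c'\ell^{-2}M+6\varepsilon^6\cJ .
\end{equation}
Together with Lemma~\ref{lem:relative}, this shows that $\beta^{-1}M\le W\le\beta M$ on $\cP_\Lambda$, with $\beta:=\ell^{16}$.

Define $r_0$ by $r_0^{-400}=C_0\varepsilon^7$, where $C_0$ is so large that $R+\sum_{\ell^2<s\le r_0}V_s\in\cL(r_0,r_0^{-400})$. Since $\varepsilon\le\ell^{-p}$, we have $r_0\ge\max\{r_*,2\ell^2,\beta^{10}\}$ once $p$ and $\ell$ are large enough. Theorem~\ref{th:stability} applies, and by~\eqref{eq:W_lower} its error term is
\[
r_0^{-380}(M+\cJ)\le C\varepsilon^{6.65}\,\varepsilon^{-6}\,W\le\sqrt\varepsilon\,W .
\]
We have found an invariant unitary $\mathcal U:=uU$ such that
\begin{equation}\label{eq:final}
(1-\sqrt\varepsilon)\,\omega W\le\mathcal U^*\widetilde\HH\,\mathcal U-E\le(1+\sqrt\varepsilon)\,\omega W .
\end{equation}
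The space $\ker M\simeq(\CC^2)^{\otimes\Lambda}$ reduces $W$. On this space, $\omega W=6\,\omega\varepsilon^6\cJ=H^{\rm Heis}$, because $1-\sigma_{ij}=2(\frac14-\mathbf S_i\cdot\mathbf S_j)$. On its orthogonal complement, $\omega W\ge3\omega/8$ by~\eqref{eq:W_lower}. In particular $\ker W=\cS_\Lambda$.

It follows from~\eqref{eq:final} that $E=E_0$ and that the ground-state space is $\mathcal U\cS_\Lambda$. As $\mathcal U$ preserves the particle number and the total spin, this is the first statement. The second one follows from~\eqref{eq:final} and the min-max principle.
\end{proof}

\begin{remark}[Scope of the result]
The theorem describes an asymptotic regime, in which $v_0$ and $J$ are exponentially small in $\ell$, and we made no attempt to optimize the constants. The electrodes play three roles. They carry the charge which compensates that of the sample, they produce the offset $\omega$, and, through~\eqref{eq:screening}, they make the repulsion between different orbitals negligible compared with $t$. Our proof does not cover unscreened Coulomb forces or twisted bilayers, and we make no claim at positive temperature.
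\end{remark}

\section*{Use of generative AI}
The results and the text of this article were produced by an AI system.

\end{document}
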